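\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Extended states on the hyperbolic space]{Limiting absorption and absolute continuity for stationary random metrics and potentials on the hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hyperbolic space of dimension $n\ge2$ with its metric, or a potential, perturbed by a small stationary random field of finite range. Such a perturbation does not decay, so the geometry need not have any limit at infinity. We prove bounds for the resolvent which are uniform up to the real axis. It follows that, at weak disorder, the spectrum is almost surely purely absolutely continuous on any prescribed compact interval above $(n-1)^2/4$. This establishes extended states for the continuum Anderson model on the hyperbolic space, with any bounded single-site distribution.
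\end{abstract}

\maketitle

\section{Introduction}

The usual criteria for the absolute continuity of the Laplace--Beltrami operator on a negatively curved end require the geometry to settle down at infinity. In \cite{K2}, for instance, the growth rate $\Delta_g r$ of the Riemannian measure must converge at an integrable speed. One would like to know whether this is really what makes waves escape, or whether exponential expansion is enough when the medium is disordered everywhere. This is the problem of extended states for the Anderson model, posed on the hyperbolic space. In this paper we solve it at weak disorder, in every dimension, for random metrics as well as for random potentials.

We begin with the terminology. Let $\HH=(\HH^n,g_0)$ be the hyperbolic space of curvature $-1$ and dimension $n\ge2$. Let $d$ be its distance, and set
\[
 H_0:=-\Delta_{g_0},\qquad \rho:=\frac{n-1}{2},\qquad r_p:=d(p,*).
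\]
The spectrum of $H_0$ is $[\rho^2,\infty)$. We fix a cocompact lattice $\Gamma$ in the identity component of the isometry group, and numbers $r_0,N_0\ge1$.

\begin{defi}[{\bf random medium}]
{\rm Let $\cX\subset\HH$ have at most $N_0$ points in each unit ball, and let $\omega=(\omega_a)_{a\in\cX}$ be independent random elements. Let $A_\omega$ be a $C^1$ field of symmetric endomorphisms of $T\HH$ and $V_\omega$ a real function, jointly measurable in $(\omega,p)$. We call
\begin{equation}\label{H}
 H=H_\omega:=-\operatorname{div}\bigl((1+A_\omega)\nabla\bigr)+V_\omega
\end{equation}
a {\it random medium of size $\lambda$} if
\begin{enumerate}[(M1)]
\item $A_\omega(p)$ and $V_\omega(p)$ depend only on the $\omega_a$ with $d(a,p)\le r_0$;
\item the law of $(A_\omega,V_\omega)$ is invariant under $\Gamma$;
\item $|A_\omega|+|\nabla A_\omega|+|V_\omega|\le\lambda$.
\end{enumerate}}
\end{defi}

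For small $\lambda$, $H$ is self-adjoint on the Sobolev space $H^2(\HH)$. We write $R(z):=(H-z)^{-1}$ and $R_0(z):=(H_0-z)^{-1}$, and we use the weighted norms
\[
 \|u\|_{\varepsilon,p}^2:=\int_\HH e^{-2\varepsilon r_p}\,\cE(u),\qquad \cE(u):=|u|^2+|\nabla u|^2 .
\]
Let $\cB_p$ be the set of functions $f$ supported in the ball $B(p,1)$ with $\|f\|_{L^2}\le1$. Our main results are the following.

\begin{thm}[{\bf limiting absorption}]\label{main1}
Let $I\subset(\rho^2,\infty)$ be a compact interval, and let $\varepsilon>0$, $m\ge2$. There are positive constants $\lambda_0,\eta_0,C$, depending only on $n,\Gamma,r_0,N_0,I,\varepsilon,m$, such that every random medium of size $\lambda_0$ satisfies
\begin{equation}\label{LAP}
 \EE\sup_{f\in\cB_p}\|R(E\pm i\eta)f\|_{\varepsilon,p}^m\le C
 \qquad(p\in\HH,\ E\in I,\ 0<\eta\le\eta_0).
\end{equation}
For each $f\in\cB_p$ and almost every $E\in I$, the limits $R(E\pm i0)f$ exist in the norm $(\EE\|*\|_{\varepsilon,p}^2)^{1/2}$.
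\end{thm}

\begin{thm}[{\bf absolute continuity}]\label{main2}
Let $I\subset(\rho^2,\infty)$ be a compact interval. There is $\lambda_0>0$ such that, for every random medium of size $\lambda_0$, the following holds with probability one: the spectrum of $H_\omega$ contains $I$ and is purely absolutely continuous in $I$.
\end{thm}

\begin{cor}[{\bf random metrics}]\label{metric}
Let $I$ be as above. There is $\lambda_1>0$ with the following property. If $g_\omega$ is a random smooth metric on $\HH$ satisfying {\rm (M1)}, {\rm (M2)} and $\|g_\omega-g_0\|_{C^2}\le\lambda_1$, then the conclusion of Theorem \ref{main2} holds for $-\Delta_{g_\omega}$.
\end{cor}

\begin{cor}[{\bf Anderson model}]\label{anderson}
Let $v$ be a bounded real function with compact support, and let $(\omega_\gamma)_{\gamma\in\Gamma}$ be independent, identically distributed, bounded real random variables. If $|\lambda|$ is small, depending on these data and $I$, then the conclusion of Theorem \ref{main2} holds for
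\[
 -\Delta_{g_0}+\lambda\sum_{\gamma\in\Gamma}\omega_\gamma\,v\circ\gamma^{-1}.
\]
\end{cor}

Nothing is assumed about the regularity of the distribution or the sign of $v$; Bernoulli variables are allowed. Bounded finite-range functions of a homogeneous Poisson process are covered too.

Let us compare these statements with earlier work. For asymptotically hyperbolic manifolds, the resolvent was analysed by Mazzeo and Melrose \cite{MM}. Kumura gave a criterion in terms of the distance function $r$ alone; with one end it reads as follows.

\begin{thm}[Kumura \cite{K2}]
Suppose that, outside a compact set, a complete manifold is an end with radial coordinates on which
\[
 \nabla dr\ge\{\alpha+O(r^{-1-\delta})\}(g-dr\otimes dr),\qquad \Delta_gr=\beta+O(r^{-1-\delta}),
\]
with $\alpha,\beta,\delta>0$. Then the limiting absorption principle holds, and $-\Delta_g$ is absolutely continuous, on $(\beta^2/4,\infty)$.
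\end{thm}

See Ito and Skibsted \cite{IS} for a more general theory. The decay cannot simply be dropped. There are rotationally symmetric metrics whose curvature tends to $-1$ and which have embedded eigenvalues \cite{K1,JL1} or singular continuous spectrum \cite{JL2}. Corollary \ref{metric} shows that independence can take the place of decay.

On the side of random operators, the closest result concerns trees.

\begin{thm}[Klein \cite{Kl}]
Consider the adjacency operator of a regular tree of degree $K+1\ge3$, perturbed by $\lambda$ times a bounded independent identically distributed potential. Given a compact interval in $(-2\sqrt K,2\sqrt K)$, the spectrum in it is almost surely purely absolutely continuous for small $|\lambda|$.
\end{thm}

Other proofs and extensions are in \cite{ASW,FHS,KS,AW,AISW}. They rest on the exact recursion which the Green function satisfies when a graph falls apart after finitely many points are removed. The hyperbolic space has no such structure. Delocalization on hyperbolic lattices has been studied numerically \cite{CMB}, but we know of no earlier proof for the Anderson model on $\HH^n$. The recent preprint \cite{OA} states absolute continuity on an energy interval for the discrete model on $\mathbb Z^d$, $d\ge3$, with weak uniformly distributed disorder. We make no use of it.

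Our proof is a continuity argument in the strength of the disorder. Suppose that $R(z)$ is close to $R_0(z)$ in the mean. Then most half-spaces absorb waves (Section 3). Disjoint half-spaces are independent, so the places with no absorbing half-space nearby form a subcritical percolation. We cross these places with a Carleman estimate whose weight is built from a first-passage distance (Section 4). This gives bounds and some exponential decay for $R(z)$, uniformly in $\im z$ (Sections 5 and 6). By these bounds, $R(z)$ becomes deterministic as $\lambda\to0$. The positivity of the flux and the mixing of the geodesic flow force the limit to be $R_0$ (Section 7), which improves the assumption we started from.

Several ingredients are classical. We estimate a solution by its flux, as in the method of Eidus used in \cite{K2}. The view of extended states as a stability property that comes from independent branches is that of \cite{Kl,ASW,FHS}. Carleman estimates and unique continuation at hyperbolic infinity go back to Mazzeo \cite{Ma}. We also use Runge approximation by duality, the Peierls argument, and the Efron--Stein inequality.

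\section{Notation and a Carleman estimate}

We use the model $\HH=\{p=(x,y)\mid x\in\mathbb R^{n-1},\,y>0\}$, in which
\begin{equation}\label{cosh}
 \cosh d\bigl((x,y),(x',y')\bigr)=\frac{|x-x'|^2+y^2+y'^2}{2yy'} .
\end{equation}
The Euclidean length of $p$ is $|p|$. We list the remaining notation:
\begin{align*}
 &o:=(0,1);\qquad r:=r_o;\qquad \|*\|_\varepsilon:=\|*\|_{\varepsilon,o};\qquad (u,v):=\textstyle\int uv;\\
 &S_p(t):=\{t\le r_p<t+1\};\qquad S(t):=S_o(t);\\
 &\Pi:=\{z=E+i\eta\mid E\in I,\ 0<\eta\le\eta_0\};\qquad k:=\sqrt{E-\rho^2}.
\end{align*}
Integrals are taken with the hyperbolic measure, and $\|*\|$ is the $L^2$-norm. Throughout, $z\in\Pi$. The small constants $\lambda_0$ and $\eta_0$ will be decreased finitely many times. Constants written $C$, or implied by $\lesssim$ and $\asymp$, never depend on $z$, on $\omega$, or on the particular medium.

In Sections 2--5, $H$ is a single operator of the form \eqref{H} satisfying (M3) with $\lambda=\lambda_0$. Its coefficients are real, so $R(z)$ is symmetric for the bilinear pairing $(\,,\,)$. If $u=R(z)f$, and $\chi$ is a bounded real Lipschitz function with $\chi f=0$, then
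\begin{equation}\label{flux}
 \eta\|u\|^2=\im\,(u,\overline f),\qquad
 \eta\int\chi|u|^2=\im\int\overline u\,\langle(1+A)\nabla u,\nabla\chi\rangle .
\end{equation}

Write $z=\zeta(2\rho-\zeta)$ with $\re\zeta>\rho$, so that $\zeta\to\rho-ik$ as $z\to E+i0$. The kernel of $R_0(z)$ has the form
\begin{equation}\label{kernel}
 (\cosh d)^{-\zeta}\,\Lambda_\zeta(\cosh^{-2}d),
\end{equation}
where $\Lambda_\zeta$ is holomorphic in the unit disc and depends continuously on $\zeta$ up to $\re\zeta=\rho$; see \cite{GZ}. In particular, if $f\in L^2$ has compact support, then $R_0(z)f$ extends continuously to $\overline\Pi$ in each norm $\|*\|_\varepsilon$.

Let $Q$ run over the half-open dyadic cubes of $\mathbb R^{n-1}$, with center $x_Q$ and side $\ell_Q$. Each cube has $2^{n-1}\ge2$ children. The tiles
\[
 T_Q:=Q\times(\ell_Q/2,\ell_Q]
\]
partition $\HH$, and we put $p_Q:=(x_Q,\ell_Q)$. Two cubes are {\it adjacent} if the closures of their tiles meet. This defines a graph whose degrees are bounded by some $D_n$. For some $L=L(n)\ge1$, its graph distance satisfies
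\[
 L^{-1}\dist(Q,Q')\le d(p_Q,p_{Q'})\le L\dist(Q,Q').
\]
We fix
\begin{equation}\label{tau}
 \tau:=\frac1{20L^2},\qquad\kappa:=4L\tau .
\end{equation}

\begin{lem}[{\bf Carleman estimate}]\label{carleman}
If $\lambda_0$ and $\eta_0$ are small, then
\[
 \|v\|_{H^2}\le C\,\|y^{-\tau}(H-z)y^{\tau}v\|\qquad\text{for all } v\in H^2(\HH).
\]
\end{lem}
\begin{proof}
The operator $y^{-\tau}(H-H_0-i\eta)y^\tau\colon H^2\to L^2$ has norm $O(\lambda_0+\eta_0)$. Hence it suffices to treat $H=H_0$, $z=E$, $v\in C_0^\infty$. Put $s=-\log y$. Multiplication by $e^{\rho s}$ is unitary onto $L^2(dx\,ds)$, and transforms $y^{-\tau}(H_0-E)y^\tau$ into
\[
 P=P_1+2\tau\partial_s,\qquad P_1:=-\partial_s^2-e^{-2s}\Delta_x-k^2-\tau^2 .
\]
Since $[P_1,\partial_s]=-2e^{-2s}\Delta_x$, we have in $L^2(dx\,ds)$
\[
 \|Pv\|^2=\|P_1v\|^2+4\tau^2\|\partial_sv\|^2+4\tau\|e^{-s}\nabla_xv\|^2 .
\]
Also,
\[
 (k^2+\tau^2)\|v\|^2\le\|\partial_sv\|^2+\|e^{-s}\nabla_xv\|^2+\|P_1v\|\,\|v\|.
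\]
Thus $\|v\|\lesssim\|Pv\|$, and the elliptic estimate gives the bound in $H^2$.
\end{proof}

\section{Absorption in a half-space}

The purpose of this section is Proposition \ref{absorb}. It says that, if the medium in a half-space responds almost like the free one, then every solution nearby is controlled by the amount absorbed in that half-space. Set
\[
 D:=\{|p|<1\},\qquad D':=\{|p|<1/2\},\qquad\Sigma:=\{1/2\le|p|\le3/4\}.
\]
On $D$ we have $y\asymp e^{-r}$.

\begin{lem}[{\bf Runge approximation}]\label{runge}
Let $E\in I$, and let $e\in C_0^\infty(D')$ be real. Then
\[
 \inf_g\bigl\|y^{1/2}\bigl(\re R_0(E+i0)e-\im R_0(E+i0)g\bigr)\bigr\|_{L^2(\Sigma)}=0,
\]
where $g$ runs over the real functions in $C_0^\infty(\HH)$.
\end{lem}
\begin{proof}
Let $h$ be real and supported in $\Sigma$, with $y^{-1/2}h\in L^2$. Suppose that $h$ annihilates every $\im R_0(E+i0)g$. By the Hahn--Banach theorem, it suffices to show that $(h,R_0(E+i0)e)=0$.

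Since $\int_\Sigma y^{1+2\rho}<\infty$, we have $y^\rho h\in L^1$. Hence $U:=R_0(E+i0)h$ is defined on $D'$, and it is real analytic there. By assumption, $U$ is real. By \eqref{cosh} and \eqref{kernel}, $U=y^{\rho-ik}F(x,y)$, with $F$ real analytic in a full neighborhood of $(0,0)\in\mathbb R^n$.

Suppose that $F\not\equiv0$, and let $F_j(x)y^j$ be the first nonzero term of its expansion in $y$. Then $U=\overline U$ gives
\[
 y^{-2ik}F_j(x)=\overline{F_j(x)}+O(y)\qquad(y\to0),
\]
which is impossible because $k\ne0$. Hence $U=0$ on $D'$, and $(h,R_0(E+i0)e)=(U,e)=0$.
\end{proof}

Fix $\varepsilon_0>0$ with $\log(1/2\varepsilon_0)>r_0+1$. For a cube $Q$, define an isometry and two half-spaces by
\[
 \alpha_Q(p):=(x_Q,0)+\varepsilon_0\ell_Q\,p,\qquad D_Q:=\alpha_QD,\qquad
 D_Q^*:=\{|p-(x_Q,0)|<\ell_Q/2\}.
\]
We shall use three facts.
\begin{enumerate}[(i)]
\item $D_Q^*$ contains the $(r_0+1)$-neighborhood of $D_Q$.
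\item Disjoint cubes have disjoint $D_Q^*$.
\item No $D_Q^*$ meets the axis $\{x=0\}$. Hence no $D_Q$ meets $B(o,1)$.
\end{enumerate}
Fix $t_0$ such that $B_1:=B(o,t_0)$ meets $D'$ and contains $\alpha_{Q'}^{-1}T_Q$ whenever $Q'$ is a child of $Q$. Put $B_2:=B(o,t_0+1)$.

For a finite set $\cG$ of real functions in $C_0^\infty(\HH)$ and an isometry $\alpha$, we measure the deviation from the free medium by
\begin{equation}\label{theta}
 \theta(H,\alpha):=\sum_{g\in\cG}\Bigl\|\bigl(R(z)-R_0(z)\bigr)(g\circ\alpha^{-1})\Bigr\|_{1/2,\,\alpha(o)} .
\end{equation}

\begin{prop}\label{absorb}
For every $\sigma>0$ there are $\cG$, $\delta>0$ and $C_\sigma$ such that the following holds when $\lambda_0,\eta_0$ are small. Let $H'$ be a second operator of size $\lambda_0$ which coincides with $H$ on $D$ and has $\theta(H',\mathrm{id})\le\delta$. If $u\in H^2(\HH)$ and $f:=(H-z)u$ vanishes on $D$, then
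\begin{equation}\label{abs}
 \int_{B_1}\cE(u)\le\sigma\int_{D\cup B_2}y\,\cE(u)+C_\sigma\Bigl(\eta\int_D|u|^2+\int_{B_2}|f|^2\Bigr).
\end{equation}
\end{prop}
\begin{proof}
Let $e_1,e_2,\dots$ be real functions in $C_0^\infty(B_1\cap D')$ with dense span in $L^2(B_1\cap D')$. Given $\sigma_1>0$, there is $N$ such that, for $\lambda_0\le1/N$,
\begin{equation}\label{ucp}
 \|u\|_{H^1(B_1)}\le\sigma_1\|u\|_{L^2(B_2)}+N\Bigl(\sum_{j\le N}|(u,e_j)|+\|f\|_{L^2(B_2)}\Bigr).
\end{equation}
Otherwise, take counterexamples with $N\to\infty$ and $\|u\|_{H^1(B_1)}=1$. They are bounded in $H^2_{\rm loc}(B_2)$. A subsequence converges in $H^1(B_1)$ to a nonzero eigenfunction of $H_0$ in $B_2$ which vanishes on $B_1\cap D'$. This contradicts analyticity.

Let $\sigma_2>0$, and let $R'$ be the resolvent of $H'$ at $z$. We use Lemma \ref{runge}, the continuity of $R_0$ on $\overline\Pi$, and the compactness of $I$. For small $\eta_0$ and $\delta$, they give a finite set $\cG\supset\{e_1,\dots,e_N\}$ with this property: for each $z\in\Pi$ and $e\in\{e_1,\dots,e_N\}$, some $g\in\cG$ satisfies
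\begin{equation}\label{approx}
 \|y^{1/2}(\re R'e-\im R'g)\|_{L^2(\Sigma)}\le\sigma_2 .
\end{equation}
Moreover, $\eta\|R'g\|^2=\im(R'g,g)\le C_\cG$ for all $g\in\cG$.

Let $\chi$ be a smooth function of $|p|$, with values in $[0,1]$, equal to $1$ on $D'$ and to $0$ for $|p|\ge3/4$. Its hyperbolic gradient and Hessian are $O(y)$. Hence
\[
 h:=(H'-z)(\chi u)=[H,\chi]u
\]
is supported in $\Sigma$, and $|h|\lesssim y\,\cE(u)^{1/2}$. For real $g$, the resolvent identity gives $\im R'g=\eta R'\,\overline{R'g}$. Therefore
\begin{equation}\label{herg}
 |(h,\im R'g)|=\eta\,|(\chi u,\overline{R'g})|\le\sqrt{C_\cG\,\eta}\;\|u\|_{L^2(D)}\qquad(g\in\cG).
\end{equation}
Now write
\[
 (u,e)=(h,R'e)=(h,\re R'e-\im R'g)+(h,\im R'g)+i(h,\im R'e).
\]
By \eqref{approx} and \eqref{herg},
\[
 |(u,e)|\le C\sigma_2\Bigl(\int_Dy\,\cE(u)\Bigr)^{1/2}+2\sqrt{C_\cG\,\eta}\;\|u\|_{L^2(D)},
\]
with $C$ independent of $\sigma_2$. We insert this in \eqref{ucp}. Choosing first $\sigma_1$ and then $\sigma_2$ small, we obtain \eqref{abs}.
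\end{proof}

\section{Energy estimate across the bad region}

Suppose that for every cube $Q$ we are given an operator $H^Q$ of size $\lambda_0$ which coincides with $H$ on $D_Q$. We call $Q$ {\it good} if $\theta(H^{Q'},\alpha_{Q'})\le\delta$ for at least one child $Q'$ of $Q$, and {\it bad} otherwise.

Give an edge of the graph the length $0$ if one of its ends is bad, and the length $1$ otherwise. Let $\dist_*\le\dist$ be the resulting pseudo-distance, and define $Y_Q\ge1$ by
\begin{equation}\label{Y}
 \log Y_Q:=\kappa\sup_{Q'}\Bigl\{\tfrac12\dist(Q,Q')-\dist_*(Q,Q')\Bigr\}.
\end{equation}
In this section and the next, we assume that $Y_Q<\infty$. We put $Y:=Y_Q$ on $T_Q$. The function $\log Y_Q$ changes by at most $3\kappa/2$ along an edge, so \eqref{tau} gives
\begin{equation}\label{Ylip}
 Y(q)\lesssim Y(p)\,e^{3d(p,q)/10}.
\end{equation}

The next proposition is the basis of all our estimates.

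\begin{prop}\label{key}
One can choose $\sigma$ in Proposition \ref{absorb}, depending only on $n,I,r_0$, so that the following holds. Let $f\in\cB_o$ and $u=R(z)f$, and let $\varphi_0$ be a $\tau$-Lipschitz function which is bounded above. Then
\begin{equation}\label{star}
 \int e^{2\varphi_0}Y^{-2}\cE(u)\lesssim\eta\int\Xi\,|u|^2+\int e^{2\varphi_0}|f|^2,
 \qquad \Xi:=\sum_Qe^{2\varphi_0(p_Q)}1_{D_Q}.
\end{equation}
\end{prop}
\begin{proof}
Put $\psi_0:=\varphi_0+\tau\log y$, so that $|\psi_0(p_Q)-\psi_0(p_{Q'})|\le\frac\kappa2\dist(Q,Q')$. Define
\[
 \psi_Q:=\inf_{Q'}\{\psi_0(p_{Q'})+\kappa\dist_*(Q,Q')\}.
\]
Then
\[
 \psi_0(p_Q)-\log Y_Q\le\psi_Q\le\psi_0(p_Q),\qquad|\psi_Q-\psi_{Q'}|\le\kappa\dist_*(Q,Q').
\]
Take a smooth partition of unity $\{\chi_Q\}$ with uniformly bounded derivatives, such that $\chi_Q$ vanishes outside $T_Q$ and the adjacent tiles. Set
\[
 \psi:=\sum_Q\psi_Q\chi_Q,\qquad\varphi:=\psi-\tau\log y .
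\]
The first two derivatives of $\psi$ are bounded, and {\it $\psi$ is constant on every bad tile}. Since $\kappa L+\tau\le1/4$, we also have
\begin{equation}\label{phi}
 \varphi_0-\log Y-C\le\varphi\le\varphi_0+C,\qquad|\varphi(p)-\varphi(q)|\le\tfrac14d(p,q)+C .
\end{equation}

In particular, $e^\varphi u\in H^2$. We apply Lemma \ref{carleman} to this function. We have
\[
 (H-z)e^\psi u=e^\psi f+[H,e^\psi]u,
\]
and the commutator vanishes on the bad tiles. Hence
\begin{equation}\label{step}
 \int e^{2\varphi}\cE(u)\le C\int e^{2\varphi}|f|^2+C\sum_{Q\ \rm good}e^{2\varphi(p_Q)}\int_{T_Q}\cE(u),
\end{equation}
where $C$ does not depend on $\sigma$.

For each good $Q$, choose a child $Q'$ as in the definition, and apply Proposition \ref{absorb} transported by $\alpha_{Q'}$. This is allowed, because $f=0$ on $D_{Q'}$ by (iii). The set $\alpha_{Q'}(D\cup B_2)$ lies in
\[
 W_Q:=\{|p-(x_Q,0)|<M\ell_Q\}
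\]
for a constant $M=M(n,r_0)$. A point $p=(x,y)$ belongs to a bounded number of the $W_Q$ of each size. For these cubes, $\ell_Q\ge y/M$ and $d(p,p_Q)\le\log(\ell_Q/y)+C$. So \eqref{phi} gives
\[
 \sum_{Q:\,p\in W_Q}e^{2\varphi(p_Q)}\frac y{\ell_Q}
 \lesssim e^{2\varphi(p)}\sum_{Q:\,p\in W_Q}\Bigl(\frac y{\ell_Q}\Bigr)^{1/2}\lesssim e^{2\varphi(p)}.
\]
Therefore the last term of \eqref{step} is at most
\[
 C\sigma\int e^{2\varphi}\cE(u)+CC_\sigma\Bigl(\eta\int\Xi|u|^2+\int e^{2\varphi_0}|f|^2\Bigr).
\]
We choose $C\sigma\le1/2$ and absorb the first term, which is finite. Then \eqref{star} follows from \eqref{phi}.
\end{proof}

From now on $\sigma$, $\delta$ and $\cG$ are fixed. The kernel of $\im R_0(E+i0)$ is continuous, and it is positive on the diagonal. Hence a nonnegative $g_*\in C_0^\infty(B(o,1))$ with small support satisfies
\begin{equation}\label{gstar}
 \im\,(R_0(E+i0)g_*,g_*)\ge1\qquad(E\in I),
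\end{equation}
after multiplication by a constant. We add $g_*$ to $\cG$. This only increases $\theta$, so Propositions \ref{absorb} and \ref{key} remain valid.

\section{Decay estimates}

In this section $f\in\cB_o$ and $u=R(z)f$. We apply Proposition \ref{key} with two kinds of weights.

\begin{lem}[{\bf estimate on shells}]\label{shell}
We have
\[
 \eta\|u\|^2\lesssim Y(o)^2,\qquad\int_{S(t)}Y^{-2}\cE(u)\lesssim Y(o)^2\quad(t\ge0).
\]
\end{lem}
\begin{proof}
Take $\varphi_0=-\tau|r-t|$. The cubes with $p\in D_Q$ have distinct sizes, and their points $p_Q$ lie within bounded distance of the vertical geodesic through $p$. Along any geodesic, with a suitable arc length parameter $s$, we have $r=\min r+|s|+O(1)$. Hence $\Xi\lesssim1$, and
\[
 \int_{S(t)}Y^{-2}\cE(u)\lesssim\eta\|u\|^2+1 .
\]
By \eqref{flux}, $\eta\|u\|^2\le\|u\|_{L^2(B(o,1))}$. The case $t=0$ now gives $\|u\|_{L^2(B(o,1))}\lesssim Y(o)^2$, and both assertions follow.
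\end{proof}

Put $o_i:=(0,2^{-i})$. We call $i$ {\it regular} if $Y(o_i)=1$. Let $\nu_N$ be the number of regular $i$ with $2\le i<N$.

\begin{lem}[{\bf decay along a geodesic}]\label{decay}
There is $c=c(n,I,r_0)>0$ such that
\[
 \int_{B(o_N,r_0+1)}\cE(u)\lesssim Y(o)^2\,Y(o_N)^2\,e^{-c\nu_N}\qquad(N\ge0).
\]
\end{lem}
\begin{proof}
For $j\in\mathbb Z$, set
\[
 U_j:=\{2^{-j-1}<|p|\le2^{-j}\},\qquad F_j:=\eta\int_{U_j}|u|^2,\qquad\Phi_j:=\sum_{l\ge j}F_l .
\]
Take $\varphi_0=-\tau r_{o_i}$ with $i\ge0$. If $D_Q$ meets $U_j$, then $|x_Q|\asymp2^{-j}$ and $\ell_Q\lesssim2^{-j}$, because $|x_Q|\ge\ell_Q/2$. So \eqref{cosh} gives
\[
 e^{d(p_Q,o_i)}\gtrsim2^{|i-j|}\,\frac{2^{-j}}{\ell_Q}.
\]
Summing over the sizes, we get $\Xi\lesssim2^{-2\tau|i-j|}$ on $U_j$. Thus \eqref{star} becomes
\begin{equation}\label{Mi}
 M_i:=\int e^{-2\tau r_{o_i}}Y^{-2}\cE(u)\lesssim\sum_j2^{-2\tau|i-j|}F_j+2^{-2\tau i}.
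\end{equation}

Let $i\ge2$ be regular. In \eqref{flux}, take for $\chi$ a cut-off which equals $1$ for $|p|\le2^{-i-1}$ and $0$ for $|p|\ge2^{-i}$. Then $\chi f=0$, and $|\nabla\chi|\lesssim2^iy\asymp e^{-r_{o_i}}$ on $U_i$. By \eqref{Ylip} and $2\tau+3/5\le1$, we obtain
\begin{equation}\label{sv}
 \Phi_{i+1}\lesssim\int e^{-r_{o_i}}\cE(u)\lesssim M_i .
\end{equation}

Let $0<c\le\tau\log2$, and put
\[
 w_j:=\exp(c\,\nu_{\min\{j,N\}}),\qquad X:=\sum_jw_jF_j<\infty .
\]
We have $w_i\le2^{\tau|i-j|}w_j$, and $w_i\le2^{\tau i}$ for $i\ge0$. Hence \eqref{Mi} implies
\begin{equation}\label{sumM}
 \sum_{i\ge0}w_iM_i\lesssim X+1,
\end{equation}
with a constant independent of $c$ and $N$. The difference $w_{i+1}-w_i$ vanishes unless $i\ge2$ is regular, and it is at most $2cw_i$. Summation by parts, \eqref{sv} and \eqref{sumM} give
\[
 X=\eta\|u\|^2+\sum_i(w_{i+1}-w_i)\Phi_{i+1}\le\eta\|u\|^2+Cc\,(X+1).
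\]
Fix $c$ with $Cc\le1/2$. Then $X\lesssim Y(o)^2$ by Lemma \ref{shell}. So \eqref{sumM} gives $M_N\lesssim Y(o)^2e^{-c\nu_N}$, and the lemma follows from \eqref{Ylip}.
\end{proof}

\section{Percolation of bad cubes and moment estimates}

Now let $H$ be a random medium of size $\lambda_0$, and set
\[
 \Theta(H,z):=\sup_\alpha\EE\,\theta(H,\alpha),
\]
the supremum being over all isometries. Condition (M2) is not used in this section. The other conditions, and the value of $\Theta$, are unchanged when the medium is moved by an isometry.

We define $H^Q$ by keeping the $\omega_a$ with $a\in D_Q^*$ and replacing the others by independent copies. New copies are taken for each $Q$. Then $H^Q$ has the same law as $H$, and it coincides with $H$ on $D_Q$ by (i). By (ii), the operators $H^Q$ attached to pairwise disjoint cubes are independent. Assume that
\begin{equation}\label{hyp}
 \Theta(H,z)\le b\,\delta
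\end{equation}
for a small $b>0$. Then $\PP\{\theta(H^Q,\alpha_Q)>\delta\}\le b$ for each $Q$.

\begin{lem}\label{indep}
Any $j$ distinct cubes are all bad with probability at most $b^{j/2}$.
\end{lem}
\begin{proof}
Inclusion makes the given family a forest. Call a member {\it exposed} if one of its dyadic children contains no member of the family, and choose one such child for it. Every leaf is exposed. A member which is not exposed has at least two immediate successors in the forest, and there are fewer such members than leaves. So at least $j/2$ members are exposed.

The chosen children are pairwise disjoint. Indeed, they are distinct, and if one were strictly contained in another, then so would be its parent, or the parent would equal it. This is excluded by the choice. If all the members are bad, then $\theta(H^{Q'},\alpha_{Q'})>\delta$ for every chosen child $Q'$, and these events are independent.
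\end{proof}

\begin{lem}\label{peierls}
Let $m\ge1$. If $b$ is small, depending on $m,n,c$, then for all $Q$ and $N$,
\[
 \PP\{Y_Q=1\}\ge\tfrac12,\qquad\EE\,Y_Q^m\le2,\qquad\EE\,e^{-mc\nu_N}\le C_m\,e^{-mcN/2}.
\]
\end{lem}
\begin{proof}
Call a self-avoiding path with $l\ge1$ edges {\it heavy} if more than $l/4$ of its vertices are bad. Suppose that
\[
 h:=\tfrac12\dist(Q,Q')-\dist_*(Q,Q')>0 .
\]
Take a self-avoiding path from $Q$ to $Q'$ which realizes $\dist_*$, and let $l$ be its number of edges. Then $l\ge2h$, and more than $l/2$ of the edges have a bad end. So the path is heavy.

Put $\beta:=4D_nb^{1/8}$, and assume $\beta\le1/4$. Prescribe starting points and lengths $l_1,\dots,l_j\ge1$, with sum $l$. There are at most $D_n^l$ families of paths with these data, and at most $4^l$ subsets of the vertices of each family. By Lemma \ref{indep},
\begin{equation}\label{heavy}
 \PP\{\text{there are vertex-disjoint heavy paths with these data}\}\le\beta^{\,l}.
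\end{equation}
In particular,
\[
 \PP\{Y_Q>1\}\le\sum_{l\ge1}\beta^l,\qquad \EE\,Y_Q^m\le1+\sum_{l\ge1}e^{m\kappa l/2}\beta^l .
\]
This proves the first two assertions.

If $\nu_N\le N/2-2$, then at least $N/2$ indices $i\in[2,N)$ are not regular. For each of them, a heavy path of some length $l_i$ starts at the tile containing $o_i$. Along this path, $-\log_2\ell_Q$ stays in $[i-l_i,i+l_i]$. By Vitali's covering lemma, we can select pairwise disjoint intervals among these, with $\sum9l_i\ge N/2$. The selected paths are vertex-disjoint. We sum \eqref{heavy} over the at most $2^N$ sets of selected indices and over the lengths. Since $\sum_{l\ge1}\beta^{l/2}\le1$, we get
\[
 \PP\{\nu_N\le N/2-2\}\le2^N\beta^{N/36}.
\]
The last assertion follows when $2\beta^{1/36}\le e^{-mc/2}$.
\end{proof}

Put $c_1:=c/4$. It is important that this rate does not depend on $m$ or $b$.

\begin{prop}\label{moments}
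For all $\varepsilon>0$ and $m\ge2$ there are $\delta_0>0$ and $C$ such that $\Theta(H,z)\le\delta_0$ implies the following, for all $p,q\in\HH$:
\begin{align}
 &\EE\sup_{f\in\cB_p}\|R(z)f\|_{\varepsilon,p}^m\le C,\label{m1}\\
 &\EE\sup_{f\in\cB_p}\|R(z)f\|_{H^1(B(q,r_0))}^m\le Ce^{-mc_1d(p,q)}.\label{m2}
\end{align}
Moreover, there is a random set $\mathcal O_p\subset\HH$, containing each point with probability at least $1/2$, such that
\begin{equation}\label{m3}
 \EE\int_{\mathcal O_p\cap S_p(t)}\cE(R(z)f)\le C\qquad(f\in\cB_p,\ t\ge0).
\end{equation}
\end{prop}
\begin{proof}
After an isometry, $p=o$ and $q\in B(o_N,1)$ for some $N\ge0$ with $N\ge d(p,q)$. We take $\delta_0=b\delta$, with $b$ as small as Lemma \ref{peierls} requires below.

Let $Z:=\sup(Ye^{-\varepsilon r/2})$. Lemma \ref{shell} gives $\|R(z)f\|_\varepsilon\lesssim Z^2$. If $m'\ge4m$ and $m'\varepsilon/2>n-1$, then
\[
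 \EE Z^{m'}\lesssim\sum_Qe^{-m'\varepsilon r(p_Q)/2}\,\EE Y_Q^{m'}\le C .
\]
This proves \eqref{m1}. By Lemma \ref{decay} and Schwarz's inequality, the left side of \eqref{m2} is at most
\[
 C\bigl(\EE\,Y(o)^{2m}Y(o_N)^{2m}\bigr)^{1/2}\bigl(\EE\,e^{-mc\nu_N}\bigr)^{1/2}\le Ce^{-mcN/4}.
\]
Finally, \eqref{m3} follows from Lemma \ref{shell} with $\mathcal O_o:=\{Y=1\}$.
\end{proof}

\begin{cor}[{\bf concentration}]\label{var}
There are $\delta_0>0$ and $C$ such that, if $H$ has size $\lambda\le\lambda_0$ and $\Theta(H,z)\le\delta_0$, then
\[
 \operatorname{Var}\,(R(z)f,g)\le C\lambda^2\qquad(f\in\cB_p,\ g\in\cB_q).
\]
\end{cor}
\begin{proof}
Put
\[
 X_a(f):=\|R(z)f\|_{H^1(B(a,r_0))},\qquad X_*:=\sup_{a\in\cX}e^{c_1r_p(a)/2}X_a(f).
\]
Choose $m\ge4$ with $mc_1/2>n-1$. By \eqref{m2},
\[
 \EE X_*^m\lesssim\sum_ae^{-mc_1r_p(a)/2}\le C .
\]
Since $\sum_aX_a(f)^4\lesssim X_*^2\,\|R(z)f\|_{c_1/2,p}^2$, we get from \eqref{m1}
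\begin{equation}\label{four}
 \sum_{a\in\cX}\EE X_a(f)^4\le C .
\end{equation}

Let $H^a$ be obtained from $H$ by resampling $\omega_a$, and let $R^a$ be its resolvent. By (M1) and (M3),
\[
 |((R-R^a)f,g)|=|((H^a-H)Rf,R^ag)|\lesssim\lambda\,X_a(f)\,\|R^ag\|_{H^1(B(a,r_0))}.
\]
The last factor has the same law as $X_a(g)$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that the variance is at most
\[
 \tfrac12\sum_a\EE|((R-R^a)f,g)|^2 .
\]
(It extends to countably many variables by martingale convergence.) Now Schwarz's inequality and \eqref{four} finish the proof.
\end{proof}

\section{The limit of weak disorder}

In this section we identify the limit of $R(z)$ as the size of the medium tends to zero. We use polar coordinates $(r,\xi)$ about $o$, with $\xi\in\mathbb S:=S^{n-1}$. For an isometry $\gamma$, let $|\gamma'|$ be the conformal factor of its action on $\mathbb S$. Let $L^2_c$ be the space of $L^2$ functions with compact support, and put
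\[
 \|u\|_{\rm sh}:=\sup_{t\ge0}\|u\|_{L^2(S(t))}.
\]
A change of the origin replaces this norm by an equivalent one.

The first lemma belongs to the known theory of the Poisson transform; compare \cite{St}. We include its short proof.

\begin{lem}\label{amp}
Let $E\in I$, $(H_0-E)u=f\in L^2_c$ and $\|u\|_{\rm sh}<\infty$. There are $h^\pm[u]\in L^2(\mathbb S)$, linear in $u$, such that
\begin{equation}\label{asym}
 (\sinh r)^\rho u-h^+[u]\,e^{ikr}-h^-[u]\,e^{-ikr}
\end{equation}
and its $r$-derivative tend to $0$ in $L^2(\mathbb S)$ as $r\to\infty$. If $h^-[u]=0$, then $u=R_0(E+i0)f$. For every isometry $\gamma$,
\begin{equation}\label{cocycle}
 h^\pm[u\circ\gamma]=|\gamma'|^{\rho\mp ik}\,h^\pm[u]\circ\gamma .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{kernel}, $R_0(E+i0)f$ has such an expansion, uniformly in $\xi$, with $h^-=0$. Subtracting it, we may assume that $f=0$.

Expand $(\sinh r)^\rho u$ in spherical harmonics. The coefficients $v_j$ satisfy
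\[
 v_j''+\bigl(k^2-\mu_j\sinh^{-2}r\bigr)v_j=0,\qquad\mu_j\to\infty .
\]
Each $v_j$ is a multiple of the real solution which is regular at $0$. Hence $v_j=h_j^+e^{ikr}+h_j^-e^{-ikr}+o(1)$, with $|h_j^+|=|h_j^-|$. In particular, $u=0$ if all $h_j^-$ vanish. By Fatou's lemma, $\sum|h_j^\pm|^2\lesssim\|u\|_{\rm sh}^2$.

For large $j$, define $r_j$ by $\mu_j=k^2\sinh^2r_j$. On $(0,r_j]$ the regular solution is positive, increasing and convex. Also $\int_{r_j}^\infty\mu_j\sinh^{-2}r\,dr\le k^2/2$. Gronwall's inequality on $[r_j,\infty)$ therefore gives
\[
 \sup_{r\ge1}\,(|v_j|+|v_j'|)\le C|h_j^+|,
\]
uniformly in $j$. The asymptotic formula follows by dominated convergence.

The same bound shows that the expansion of $u$ converges in $\|*\|_{\rm sh}$, and $h^\pm$ are continuous in this norm. So it suffices to verify \eqref{cocycle} when \eqref{asym} tends to zero uniformly in $\xi$ and $h^\pm$ are continuous. In that case it follows from
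\[
 r(\gamma p)=r(p)-\log|\gamma'(\xi)|+o(1)\qquad(p\to\xi).\qedhere
\]
\end{proof}

\begin{lem}[{\bf rigidity}]\label{rigid}
Let $E\in I$, and let $K\colon L^2_c\to H^1_{\rm loc}$ be linear. Assume that, for each $f\in L^2_c$, the function $u=Kf$ has the following properties.
\begin{enumerate}[{\rm (a)}]
\item $(H_0-E)u=f$ and $\|u\|_{\rm sh}<\infty$.
\item $K(f\circ\gamma)=u\circ\gamma$ for $\gamma\in\Gamma$.
\item $\im\int\overline u\,\langle\nabla u,\nabla\chi\rangle\ge0$ for $\chi=\chi_1(\xi)\chi_2(r)$, whenever $\chi_1,\chi_2\ge0$ are smooth, $\chi_2=1$ for large $r$, and $\chi_2=0$ on a ball about $o$ containing the support of $f$.
\end{enumerate}
Then $K=R_0(E+i0)$.
\end{lem}
\begin{proof}
The integral in (c) converges, since $|\nabla\chi|\lesssim e^{-r}$. By Green's formula and Lemma \ref{amp}, it equals
\[
 \lim_{t\to\infty}\im\int_{r=t}\chi\,\overline u\,\partial_ru=k\int_{\mathbb S}\chi_1\bigl(|h^+[u]|^2-|h^-[u]|^2\bigr).
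\]
Hence $|h^-[Kf]|\le|h^+[Kf]|$ almost everywhere, for every $f$.

Fix $f$, and put $h_\gamma^\pm:=h^\pm[K(f\circ\gamma)]$ for $\gamma\in\Gamma$. Apply the inequality to all finite combinations of the $f\circ\gamma$ with complex rational coefficients. By continuity, for almost every $\xi$,
\[
 \Bigl|\sum s_\gamma h_\gamma^-(\xi)\Bigr|\le\Bigl|\sum s_\gamma h_\gamma^+(\xi)\Bigr|
\]
for all finitely supported complex families $(s_\gamma)$. Thus there is a measurable function $\varpi$, with $|\varpi|\le1$, such that $h_\gamma^-=\varpi h_\gamma^+$ for all $\gamma$. It is unique if we put $\varpi=0$ where all $h_\gamma^+$ vanish. By (b) and \eqref{cocycle},
\[
 \varpi=|\gamma'|^{2ik}\,\varpi\circ\gamma\qquad(\gamma\in\Gamma).
\]

Let $G$ be the identity component of the isometry group. Fix $\xi_0\in\mathbb S$, and let $a_t\in G$ be the translations along the geodesic through $o$ and $\xi_0$, so that $|a_t'(\xi_0)|=e^{-t}$. The bounded function
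\[
 F(\alpha):=|\alpha'(\xi_0)|^{2ik}\,\varpi(\alpha\xi_0)\qquad(\alpha\in G)
\]
descends to $\Gamma\backslash G$, and satisfies $F(\alpha a_t)=e^{-2ikt}F(\alpha)$. By Moore's theorem (see \cite[Chapter III]{BM}), the flow $a_t$ on $\Gamma\backslash G$ is mixing. Hence $e^{-2ikt}\int|F|^2$ converges as $t\to\infty$. Since $k\ne0$, we get $F=0$. Thus $h^-[Kf]=0$, and Lemma \ref{amp} gives the conclusion.
\end{proof}

\begin{prop}\label{limit}
Let $\delta_0$ be small enough for Corollary \ref{var}, and for Proposition \ref{moments} with $\varepsilon=1/4$, $m=2$. Let $H_j$ be random media whose sizes tend to $0$, and let $z_j\in\Pi$. If $\Theta(H_j,z_j)\le\delta_0$ for all $j$, then $\Theta(H_j,z_j)\to0$.
\end{prop}
\begin{proof}
It suffices to prove this along a subsequence, so let $z_j$ converge. If the limit is not real, the assertion follows from the resolvent identity. Let therefore $z_j\to E\in I$.

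For $f\in L^2_c$, put $u_j:=(H_j-z_j)^{-1}f$. By \eqref{m1} and the local elliptic estimate, $\EE\|u_j\|_{H^2(B)}^2$ is bounded for every ball $B$. The embedding $H^2(B)\subset H^1(B)$ is compact. Hence, for each $\sigma'>0$, there are finitely many $g_l\in C_0^\infty(B)$ such that
\[
 \|v\|_{H^1(B)}\le\sigma'\|v\|_{H^2(B)}+\sum_l|(v,g_l)|\qquad(v\in H^2(B)).
\]
We apply this to $v=u_j-\EE u_j$. Corollary \ref{var} then shows that $\EE\|u_j-\EE u_j\|^2_{H^1(B)}\to0$.

The means $\EE u_j$ are bounded in $H^2_{\rm loc}$. By a diagonal argument and the uniform bound \eqref{m1}, we can choose one subsequence along which they converge in $H^1_{\rm loc}$ for every $f\in L^2_c$. Call the limit $Kf$. Since \eqref{m1} holds with $\varepsilon=1/4$, we obtain
\begin{equation}\label{conv}
 \EE\|u_j-Kf\|_{1/2}^2\to0\qquad(f\in L^2_c).
\end{equation}

We verify the assumptions of Lemma \ref{rigid}. Clearly $(H_0-E)Kf=f$. If $f\in\cB_p$, then $Kf$ is not random, so \eqref{m3} and \eqref{conv} give
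\[
 \tfrac12\int_{S_p(t)}\cE(Kf)\le C\qquad(t\ge0).
\]
Thus (a) holds, by linearity. Property (b) follows from (M2). Property (c) is the limit of the second identity in \eqref{flux}, whose left side is nonnegative. The passage to the limit is justified by \eqref{conv} and $|\nabla\chi|\lesssim e^{-r}$. Hence $K=R_0(E+i0)$.

Finally, choose $\alpha_j$ with $\EE\,\theta(H_j,\alpha_j)\ge\Theta(H_j,z_j)/2$. By (M2) and the cocompactness of $\Gamma$, we may assume that $\alpha_j$ converges. For $g\in\cG$, the functions $g\circ\alpha_j^{-1}$ then converge in $L^2$, with supports in a fixed ball. Now \eqref{conv}, \eqref{m1} and the continuity of $R_0$ on $\overline\Pi$ give $\EE\,\theta(H_j,\alpha_j)\to0$.
\end{proof}

\section{Proofs of the main theorems}

We recall the order in which the constants were chosen: first $\tau$; then $\sigma,\cG,\delta,\eta_0$ and a preliminary $\lambda_0$; then $c$; and then $\delta_0$, which may be taken as small as we please. The last choice is that of $\lambda_0$.

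\begin{prop}\label{boot}
For every $\delta_0>0$ there is $\lambda_0>0$ such that $\Theta(H,z)\le\delta_0$ for all random media of size $\lambda_0$ and all $z\in\Pi$.
\end{prop}
\begin{proof}
We may assume that $\delta_0$ is as in Proposition \ref{limit}. By that proposition, there is $\lambda_0>0$ such that no medium of size $\lambda_0$ has $\Theta(H,z)=\delta_0$ at any $z\in\Pi$.

Fix such a medium and $z\in\Pi$. The operators $H_t:=H_0+t(H-H_0)$, $0\le t\le1$, are random media of size $\lambda_0$. Since $\im z>0$, the resolvent identity gives
\[
 \|(H_t-z)^{-1}-(H_{t'}-z)^{-1}\|_{L^2\to H^1}\le C_z|t-t'|,
\]
uniformly in $\omega$. Hence $t\mapsto\Theta(H_t,z)$ is continuous. It vanishes at $t=0$ and never takes the value $\delta_0$. Therefore $\Theta(H,z)<\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Propositions \ref{boot} and \ref{moments} give \eqref{LAP} for $E+i\eta$, and complex conjugation gives it for $E-i\eta$. Thus $z\mapsto R(z)f$ is a bounded holomorphic function on the interior of $\Pi$, with values in the Hilbert space with norm $(\EE\|*\|_{\varepsilon,p}^2)^{1/2}$. By Fatou's theorem for functions with values in a Hilbert space, it has nontangential limits in norm at almost every point of $I$.
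\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Enlarging $I$, it suffices to prove the assertions in its interior $I^\circ$. Let $f\in\cB_p$ be real, and let $\mu_f$ be its spectral measure. By \eqref{LAP} and Fatou's lemma, almost surely
\[
 \liminf_{\eta\downarrow0}\int_I\bigl|\im\,(R(E+i\eta)f,f)\bigr|^2dE<\infty .
\]
The functions $\pi^{-1}\im(R(E+i\eta)f,f)$ converge weakly to $\mu_f$ as measures. Hence $\mu_f$ has an $L^2$ density on $I^\circ$; this is the criterion used in \cite{Kl}. Countably many such $f$ span a dense subspace. So, almost surely, $H$ has no singular spectrum in $I^\circ$.

It remains to show that the spectrum fills $I$. Take $\delta_0$ small in Proposition \ref{boot}. Since $g_*\in\cG$, \eqref{gstar} gives
\[
 \EE\im\,(R(E+i\eta)g_*,g_*)\ge\tfrac12
\]
for $E\in I$ and small $\eta$. So the density of $\EE\mu_{g_*}$ on $I^\circ$ is at least $1/2\pi$. For almost every $E\in I$, the event
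\[
 \bigl\{\im\,(R(E+i0)(g_*\circ\gamma),g_*\circ\gamma)>0\ \text{ for some }\gamma\in\Gamma\bigr\}
\]
therefore has positive probability. This event is invariant under $\Gamma$. The field $(A,V)$ has a finite range of dependence, so the action of $\Gamma$ on its law is mixing. Hence the event has probability one. By Fubini's theorem, almost surely it occurs for almost every $E\in I$. Thus $I$ is contained in the absolutely continuous spectrum.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{metric} and \ref{anderson}]
Let $1+A$ be the inverse of $g_\omega$, regarded as an endomorphism by means of $g_0$. Let $J$ be the density of the measure of $g_\omega$ with respect to that of $g_0$. Multiplication by $J^{1/2}$ transforms $-\Delta_{g_\omega}$ unitarily into \eqref{H}, with
\[
 V=J^{-1/2}\operatorname{div}\bigl((1+A)\nabla J^{1/2}\bigr).
\]
This is a random medium of size $O(\lambda_1)$, which proves Corollary \ref{metric}. For Corollary \ref{anderson}, take $A=0$, and let $\cX$ be the orbit of a point with trivial stabilizer in $\Gamma$.
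\end{proof}

\section{Further discussions}

The resolvent bound has a dynamical meaning: a wave with energy in $I$ spends a finite expected time in any bounded region.

\begin{cor}
Let $H$ be a random medium to which Theorems \ref{main1} and \ref{main2} apply. Then, for $f\in\cB_p$,
\[
 \EE\int_{-\infty}^\infty\bigl\|e^{-\varepsilon r_p}e^{-itH}1_I(H)f\bigr\|^2\,dt\le C .
\]
\end{cor}
\begin{proof}
We may assume that $f$ is real. Let $\{e_j\}$ be a real orthonormal basis of $L^2(\HH)$, and put $g_j:=e^{-\varepsilon r_p}e_j$. Almost surely, $t\mapsto(e^{-itH}1_I(H)f,g_j)$ is the Fourier transform of $\pi^{-1}1_I(E)\im(R(E+i0)f,g_j)$. By Plancherel's theorem and Fatou's lemma, the expectation in question is at most
\[
 \frac2\pi\liminf_{\eta\downarrow0}\int_I\EE\|R(E+i\eta)f\|_{\varepsilon,p}^2\,dE .
\]
This is bounded by \eqref{LAP}.
\end{proof}

We close with what the method leaves open. The constant $\lambda_0$ comes from a compactness argument and depends on $I$. So we say nothing about the bottom of the spectrum, nor about all high energies at a fixed disorder. Also, \eqref{LAP} holds at every energy of $I$, but we have constructed the boundary values only at almost every energy. Their continuity in $E$, which holds in the decaying setting of \cite{K2}, is not proved here.

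\end{document}
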